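\documentclass[12pt,authoryear]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\ind}{\mathds{1}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathrm{o}}
\newcommand{\bb}[1]{\boldsymbol{#1}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
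\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\allowdisplaybreaks

\begin{document}
\begin{frontmatter}
\title{The ratios conjecture implies the Keating--Snaith conjecture for all positive real exponents, and a Gumbel law on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\tau$ be uniform on $[T,2T]$. We assume the Riemann hypothesis and the ratios conjecture of Conrey, Farmer and Zirnbauer, the latter with any fixed power saving. Although that conjecture involves only integer powers of $\zeta$, we deduce the Keating--Snaith asymptotic for $\EE|\zeta(1/2+\ii\tau)|^{2k}$ for every real $k>0$. We also deduce Radziwi\l\l's conjecture on the exact size of the large deviations in Selberg's central limit theorem. Under the same assumptions, for every $\theta>0$, the recentered maximum of $\log|\zeta|$ over an interval of length $2(\log T)^{\theta}$ of the critical line itself converges to a Gumbel law. Its location is determined by the Keating--Snaith constant and a clustering factor defined through random unitary matrices.
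\end{abstract}
\end{frontmatter}

\tableofcontents

\section{Introduction}

\subsection{Moments and large values of the zeta function}

Let $\tau$ be uniform on $[T,2T]$ under $\PP$, with expectation $\EE$, and put $L=\log T$ and $t=\log\log T$. By \citet{Sel}, $\log|\zeta(1/2+\ii\tau)|$ is approximately Gaussian with variance $t/2$. The moments of $\zeta$ and its maxima on short intervals depend on much rarer values, for which the logarithm is proportional to $t$.

\citet{KS} conjectured that, for every real $k>0$,
\begin{equation}\label{eq:KS}
\EE|\zeta(1/2+\ii\tau)|^{2k}\sim\fa(k)\,\fg(k)\,L^{k^2}.
\end{equation}
Here, with $G$ the Barnes function,
\[
\fa(k)=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{\nu\ge0}\Big(\frac{\Gamma(k+\nu)}{\Gamma(k)\,\nu!}\Big)^2p^{-\nu},\qquad \fg(k)=\frac{G(1+k)^2}{G(1+2k)}.
\]
Formula \eqref{eq:KS} is a theorem only for $k=1$ and $k=2$, by work of Hardy--Littlewood and Ingham. For general $k$ the order of magnitude is known. The upper bound, under the Riemann hypothesis (RH), is due to \citet{Har13}, who refined \citet{Sou}. The lower bound is due to \citet{RS} and \citet{HS}.

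\citet[Conjecture~2]{Rad} predicted that the same constant corrects the Gaussian tail: for $V\sim kt$,
\begin{equation}\label{eq:LD}
\PP\big(\log|\zeta(1/2+\ii\tau)|>V\big)\sim\fa(k)\,\fg(k)\,\frac{e^{-V^2/t}}{2k\sqrt{\pi t}}.
\end{equation}
An upper bound of this order was proved by \citet{AB} for $k<2$, and by \citet{ABRo} for all $k$ under RH. \citet{AC} obtained the matching lower bound, and \citet{Hug} obtained both bounds for the argument of $\zeta$. None of these results identifies the constant.

\subsection{Maxima on expanding intervals}

\citet{FHK} predicted the law of the maximum of $\log|\zeta|$ over a random unit interval. \citet{ABR1,ABR2} proved tightness around $t-\frac34\log t$. For unitary matrices, the limit law was established by \citet{PZ} and \citet{LNPZ}.

Now let $\theta>0$, $I_\theta=[-L^\theta,L^\theta]$ and $k=\sqrt{1+\theta}$. \citet{AOR} conjectured that the maximum over $I_\theta$ is tight around $kt-(\log t)/(4k)$. \citet{Amz} conjectured that it converges to a Gumbel law with scale $1/(2k)$. \citet{Oui} recently proved a Gumbel law without RH on lines whose distance to the critical line is a large power of $t$ divided by $L$. At that distance, $\log\zeta$ is close to a short sum over primes. On the critical line the nearest zeros contribute at order one, and the location of the limit should contain the constant of \eqref{eq:LD}.

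\subsection{The ratios conjecture and related work}

The conjecture of \citet{CFZ} gives the average of any product of shifted values of $\zeta$ and $1/\zeta$. It is known to yield the correlations of the zeros \citep{CS08}. It says nothing directly about a non-integer power, and two obstacles stand in the way. First, the integer moments of $|\zeta|$ grow like those of a log-normal variable, whose moments do not determine its law. Second, \eqref{eq:KS} is carried by a set of probability about $L^{-k^2}$, which limit theorems for the zeros at a typical height do not see.

We show that RH and the ratios conjecture nevertheless imply \eqref{eq:KS}, \eqref{eq:LD} and the Gumbel law on the critical line. We know of no earlier derivation of \eqref{eq:KS}, for any non-integer $k$, from conjectures about integer powers.

Several ingredients are borrowed. Treating the primes scale by scale, with polynomials of decreasing degree, comes from \citet{Har13} and \citet{ABR1}. \citet{Har23} imitated conditioning by band-limited partitions of unity, and \citet{WX} extended his argument to the Liouville function using the ratios conjecture. Differentiating ratios to reach the zeros is due to \citet{CS07,CS08}. The separation into small primes and a local factor is that of \citet{GHK}, whose splitting conjecture was proved up to constants under RH by \citet{Heap}. The Poisson approximation of Section~\ref{sec:max}, with its averaged kernel, follows \citet{Oui}. Clusters are counted by one extreme exceedance, as in \citet{OB}.

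\subsection{Organization}

Section~\ref{sec:main} states the assumptions and the results. Section~\ref{sec:weights} replaces conditioning on the small primes by polynomial weights. Section~\ref{sec:local} identifies the local behavior of $\zeta$ under these weights. Section~\ref{sec:high} proves \eqref{eq:KS} and \eqref{eq:LD}, and Section~\ref{sec:max} treats the maximum.

\section{Assumptions, notation, and the main results}\label{sec:main}

\subsection{The assumptions}

Let $(U_p)_p$ be independent and uniform on the unit circle, with expectation $\EE_0$. For four finite lists $\bb A=(\mathcal A,\mathcal B,\mathcal C,\mathcal D)$ of complex shifts, put
\[
\cQ(\bb A)=\frac{\prod_{\alpha\in\mathcal A}\zeta(\frac12+\ii\tau+\alpha)\prod_{\beta\in\mathcal B}\zeta(\frac12-\ii\tau+\beta)}{\prod_{\gamma\in\mathcal C}\zeta(\frac12+\ii\tau+\gamma)\prod_{\delta\in\mathcal D}\zeta(\frac12-\ii\tau+\delta)}.
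\]
Let $\cQ_p$ be its Euler factor at $p$, with $p^{-\ii\tau}$ replaced by $U_p$. For a function $z$, write
\[
\langle z\rangle=\frac{\prod_{\alpha,\beta}z(\alpha+\beta)\prod_{\gamma,\delta}z(\gamma+\delta)}{\prod_{\alpha,\delta}z(\alpha+\delta)\prod_{\gamma,\beta}z(\gamma+\beta)},\qquad
\cR(\bb A)=\langle\zeta(1+\cdot)\rangle\prod_p\EE_0[\cQ_p]\,\langle1-p^{-1-\cdot}\rangle .
\]
The product converges absolutely when all real parts exceed $-1/4$. A \emph{swap} is a pair of sublists $S\subseteq\mathcal A$, $S'\subseteq\mathcal B$ with $|S|=|S'|$. It defines
\[
\bb A^{S,S'}=\big((\mathcal A\setminus S)\cup(-S'),\,(\mathcal B\setminus S')\cup(-S),\,\mathcal C,\,\mathcal D\big),\qquad \Sigma=\sum_{\alpha\in S}\alpha+\sum_{\beta\in S'}\beta .
\]
Put $\mathfrak x(\Sigma)=\EE(\tau/2\pi)^{-\Sigma}$.

\begin{conjecture}[\citealp{CFZ}, weak form]\label{conj}
There is $\delta_0\in(0,1/10)$ such that, for all fixed list lengths and every fixed $c>0$,
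\begin{equation}\label{eq:ratios}
\EE\,\cQ(\bb A)=\sum_{\text{swaps}}\mathfrak x(\Sigma)\,\cR(\bb A^{S,S'})+\OO(T^{-\delta_0}).
\end{equation}
This holds uniformly when all shifts have real part in $[c/L,1/10]$ and imaginary part at most $T^{\delta_0}$ in absolute value, and the entries of $\mathcal A$, and those of $\mathcal B$, are pairwise at least $c/L$ apart.
\end{conjecture}

The usual formulation \citep{CFZ,CS07,CS08} has error $\OO(T^{-1/2+\e})$ and a wider range of shifts. \citet{Hug} relies on a recent proof of RH that he attributes to Alp\"oge. We have not examined that proof, and we keep RH as an explicit assumption.

\subsection{The main results}

\begin{theorem}[Moments and large deviations]\label{thm:moments}
Assume RH and Conjecture~\ref{conj}. For every real $k>0$, \eqref{eq:KS} holds, and \eqref{eq:LD} holds whenever $V\sim kt$.
\end{theorem}

Let $U_N$ be a Haar-distributed $N\times N$ unitary matrix, and put $\Lambda_N(h)=\det(\mathrm{Id}-e^{-\ii h}U_N)$.

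\begin{theorem}[Limiting distribution of the maximum]\label{thm:max}
Let $k>1$. Unconditionally, as $N\to\infty$ with $V\sim k\log N$, the limit
\begin{equation}\label{eq:h}
\fh(k)=\lim\frac{\PP(\max_{0\le h\le1}\log|\Lambda_N(h)|>V)}{N\,\PP(\log|\Lambda_N(0)|>V)}
\end{equation}
exists and lies in $(0,\infty)$. Assume now RH and Conjecture~\ref{conj}. Then, for $V\sim kt$,
\begin{equation}\label{eq:unit}
\PP\Big(\max_{0\le h\le1}\log|\zeta(\tfrac12+\ii\tau+\ii h)|>V\Big)\sim\fa(k)\fg(k)\fh(k)\,\frac{Le^{-V^2/t}}{2k\sqrt{\pi t}}.
\end{equation}
Moreover, if $\theta>0$ and $k=\sqrt{1+\theta}$, then for every $x\in\R$,
\begin{equation}\label{eq:gumbel}
\PP\Big(\max_{h\in I_\theta}\log|\zeta(\tfrac12+\ii\tau+\ii h)|\le kt-\frac{\log t}{4k}+x\Big)\to\exp\Big\{-\frac{\fa(k)\fg(k)\fh(k)}{k\sqrt\pi}\,e^{-2kx}\Big\}.
\end{equation}
\end{theorem}

\begin{remark}
The statements about $\zeta$ are conditional, and we make no progress on Conjecture~\ref{conj} itself. Under RH alone, \eqref{eq:KS}, \eqref{eq:LD} and \eqref{eq:gumbel} remain open. The conjecture is used only in Lemma~\ref{lem:twisted}.
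\end{remark}

\subsection{Outline and ideas}

{\bf Step 1. Condition on a rare event.} We cut the primes into blocks and record the contribution of each block to $\log|\zeta|$ by a discrete label. Prescribing all the labels is a very rare event. We replace it by a nonnegative weight $\Psi$ that is a short trigonometric polynomial in the $p^{-\ii\tau}$.

{\bf Step 2. Apply the ratios conjecture under the weight.} Two extra numerator factors in \eqref{eq:ratios} produce the twist by $\Psi$. The power saving makes the error small relative to $\EE\Psi$. Differentiation gives all moments of $\zeta'/\zeta$ at distance of order $1/L$ from the line. Under RH these have exponential tails, so their moments do determine their law. This identifies the conditional law of $\zeta$ in a microscopic window.

{\bf Step 3. Compare with random matrices.} Summing over the labels shows that the tail probability in \eqref{eq:LD} has an asymptotic formula, with a constant that we do not compute. The same argument, with the same constant, applies to $\Lambda_N$. The exact moments of $\Lambda_N$ then identify it.

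{\bf Step 4. Count clusters.} The argument works at several distant points simultaneously. It gives the factorial moments of the number of clusters of high values, and hence \eqref{eq:gumbel}.

\subsection{Additional notation}

We treat two models together. In the \emph{arithmetic model}, $L=\log T$ and $\cZ(s)=\zeta(1/2+\ii\tau+s)$, and RH and Conjecture~\ref{conj} are assumed. In the \emph{unitary model}, $L=N$ and $\cZ(s)=\det(\mathrm{Id}-e^{-s}U_N)$. There we set $\fa\equiv1$ and $\mathfrak x(\Sigma)=e^{-N\Sigma}$. In both models $t=\log L$, and $\cQ(\bb A)$ is the ratio above formed from $\cZ(s)$ and $\cZ^*(s)=\overline{\cZ(\bar s)}$. For large $\Re s$,
\[
\log\cZ(s)=\sum_\lambda c_\lambda e^{-\lambda s}.
\]
In the arithmetic model, $\lambda=\nu\log p$ and $c_\lambda=p^{-\nu/2-\ii\nu\tau}/\nu$. In the unitary model, $\lambda\in\{1,2,\dots\}$ and $c_\lambda=-\mathrm{tr}(U_N^\lambda)/\lambda$. There each $\lambda$ is regarded as the logarithm of a ``prime'' that has no higher powers.

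Under the \emph{reference law} $\PP_0$, the $p^{-\ii\tau}$ are replaced by the $U_p$. In the unitary model, the $c_\lambda$ are replaced by independent centered complex Gaussians with $\EE_0|c_\lambda|^2=1/\lambda$.

A \emph{polynomial} means a polynomial in the $c_\lambda$ and $\overline{c_\lambda}$. Its \emph{height} is the largest sum of the indices $\lambda$ in one of its monomials. If $\Phi$ is a polynomial of height at most $L/10$ that is nonnegative under $\PP_0$, then
\begin{equation}\label{eq:mv}
\EE\Phi=(1+\OO(e^{-L/2}))\,\EE_0\Phi .
\end{equation}
In the unitary model this is an equality, by \citet{DE}. In the arithmetic model, $\Phi$ is a combination of at most $T^{1/5}$ terms $(a/b)^{-\ii\tau}$ with $ab\le T^{1/10}$. By positivity no coefficient exceeds $\EE_0\Phi$ in modulus, and each nonconstant term has mean $\OO(T^{-9/10})$.

Positions $h$ are bounded by a fixed power of $L$. In the unitary model, the positions that carry labels lie in $[0,1]$. We write
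\[
f_h(z)=\frac1L\frac{\cZ'}{\cZ}\Big(\ii h+\frac zL\Big),\qquad M(h)=\max_{0\le v\le1}\log|\cZ(\ii h+\ii v/L)| .
\]
The number $m$ of positions is fixed, and $R\ge R_0(m)$ is a large fixed integer. Terms $\oo(1)$ tend to zero as $L\to\infty$ with all other parameters fixed. Implied constants may depend on $k$, $\theta$ and $m$, but not on $R$ unless indicated. Euler's constant is $\gamma_{\mathrm E}$.

\section{Conditioning on the small primes}\label{sec:weights}

\subsection{Blocks and labels}

Put $\lambda_j=Le^{-j}$ and $J=\lfloor t-20\log t\rfloor$, so that $t^{20}\le\lambda_J\le et^{20}$. For $0\le j<J$, \emph{block} $j$ consists of the primes with $\lambda_{j+1}<\log p\le\lambda_j$. Block $J$ consists of those with $\log p\le\lambda_J$. Define
\[
Y_j(h)=\Re\sum_{\lambda=\log p\in(\lambda_{j+1},\lambda_j]}c_\lambda e^{-\ii\lambda h}\quad(j<J),\qquad Y_J(h)=\Re\sum_{\lambda\le\lambda_J}c_\lambda e^{-\ii\lambda h}.
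\]
The last sum includes prime powers. Different blocks are independent under $\PP_0$.

For $j<J$, let $\mathfrak C_j(\Delta)=\EE_0[Y_j(h)Y_j(h+\Delta)]$. The prime number theorem and partial summation (only the latter in the unitary model) give
\begin{equation}\label{eq:cov}
\mathfrak C_j(0)=\tfrac12+\OO(t^{-20}),\qquad \mathfrak C_j(\Delta)\ll\frac{e^j}{L|\Delta|}+t^{-20}.
\end{equation}
Locally uniformly in $\kappa>0$,
\begin{equation}\label{eq:base}
\EE_0e^{2\kappa Y_J(h)}\sim\fa(\kappa)\,(e^{\gamma_{\mathrm E}}\lambda_J)^{\kappa^2}.
\end{equation}
This is a Gaussian computation in the unitary model. In the arithmetic model, the left side is asymptotic to $\prod_{\log p\le\lambda_J}\EE_0|1-U_pp^{-1/2}|^{-2\kappa}$, and the binomial series and Mertens' formula give \eqref{eq:base}.

A \emph{linear statistic} is a sum $A=\sum_\lambda(b_\lambda c_\lambda+b'_\lambda\overline{c_\lambda})$ with deterministic coefficients. Its \emph{size} $\sigma(A)$ is defined in the two models by
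\[
\sigma(A)^2=\sum_p\Big(\sum_{\nu\ge1}\frac{|b_{\nu\log p}|+|b'_{\nu\log p}|}{p^{\nu/2}}\Big)^2,\qquad \sigma(A)^2=\sum_\lambda\frac{(|b_\lambda|+|b'_\lambda|)^2}{\lambda}.
\]
Hoeffding's inequality, or the Gaussian tail bound, gives
\begin{equation}\label{eq:hoeff}
\PP_0(|A|>x)\le4\exp(-cx^2/\sigma(A)^2).
\end{equation}
We have $\sigma(Y_j)\ll1$ for $j<J$, and $\sigma(Y_J)^2\ll\log t$. With bounded coefficients, the terms having $\nu\ge2$ and $\lambda>\lambda_J$ have total size $\OO(t^{-20})$. We write $A_j$ for the part of $A$ coming from the primes of block $j$ and their powers.

Fix $\phi\ge0$ with $\int\phi=1$, with Fourier transform supported in $[-1,1]$, and with $\phi(x)\ll\exp(-|x|^{2/3})$. The squared modulus of the Fourier transform of a suitable Gevrey bump function will do. Poisson summation gives $\sum_{n\in\Z}\phi(x-n)=1$. Hence $\phi\le1$, and Bernstein's inequality gives $|\phi^{(n)}|\le1$ for all $n$. For $u\in j^{-10}\Z$ put $\chi_{j,u}(x)=\phi(j^{10}(x-u))$. Then
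\begin{equation}\label{eq:chi}
\sum_u\chi_{j,u}(x)=1,\qquad\sum_{u:|u-x|>j^{-2}}\chi_{j,u}(x)\ll e^{-j^5}.
\end{equation}

Using additional randomness, independent for different pairs $(j,h)$, define the \emph{label} $u_j(h)$ to equal $u$ with conditional probability $\chi_{j,u}(Y_j(h))$. A label is \emph{admissible} if $|u_j|\le j$. Let $\nu_j$ be the law of an $\mathcal N(0,1/2)$ variable rounded down to $j^{-10}\Z$.

\subsection{Polynomial weights}

Put $n_j=2j^{30}$ and $\epsilon_j(x)=(j^{10}x)^{n_j}/n_j!$. Let $D_{j,u}$ be the sum of $\epsilon_j$ and the Taylor polynomial of $\chi_{j,u}$ at $0$ of degree $n_j-1$. By Taylor's theorem,
\begin{equation}\label{eq:D}
\chi_{j,u}\le D_{j,u}\le\chi_{j,u}+2\epsilon_j\quad\text{on }\R .
\end{equation}

\begin{lemma}[One block]\label{lem:block}
Let $R_0(m)\le j\le J$, let $h_1,\dots,h_m$ be positions, and let $u_1,\dots,u_m$ be admissible. Put
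\[
\chi_j=\prod_i\chi_{j,u_i}(Y_j(h_i)),\qquad\Psi_j=\prod_iD_{j,u_i}(Y_j(h_i)).
\]
\begin{enumerate}
\item[(i)] We have $\EE_0\Psi_j^2\ll1$ and $0\le\Psi_j-\chi_j\le\mathcal E_j$, where $\mathcal E_j$ is a nonnegative polynomial with $\EE_0\mathcal E_j\ll e^{-j^6}$. Both $\Psi_j$ and $\mathcal E_j$ have height at most $mn_j\lambda_j$.
\item[(ii)] If $j<J$ and $|\mathfrak C_j(h_i-h_{i'})|\le j^{-4}$ for $i\ne i'$, then $\EE_0\chi_j$ and $\EE_0\Psi_j$ both equal $(1+\OO(j^{-2}))\prod_i\nu_j(u_i)$. In particular they exceed $e^{-j^3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:hoeff}, for $q\le j$ the $L^q(\PP_0)$ norm of $\epsilon_j(Y_j(h))$ is at most $(Cj^{11}/\sqrt{n_j})^{n_j}\le e^{-j^6}$. Part (i) follows from \eqref{eq:D} and H\"older's inequality, with
\[
\mathcal E_j=2\sum_i\epsilon_j(Y_j(h_i))\prod_{i'\ne i}D_{j,u_{i'}}(Y_j(h_{i'})).
\]

For (ii), note that $\widehat\chi_{j,u}$ is supported in $[-j^{10},j^{10}]$ and has bounded $L^1$ norm. On this range of frequencies, the characteristic function of $(Y_j(h_i))_i$ under $\PP_0$ is that of a Gaussian vector with the same covariance, up to an error $\OO(j^{40}\sum_{\log p>\lambda_J}p^{-2})=\OO(e^{-t^{19}})$. There is no error in the unitary model. So we may compute $\EE_0\chi_j$ with this Gaussian vector.

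Where $|x_i-u_i|\le j^{-4}$ for all $i$, its density is $(1+\OO(j^{-2}))\prod_i\pi^{-1/2}e^{-u_i^2}$. Elsewhere $\prod_i\chi_{j,u_i}(x_i)\ll e^{-j^4}$. Since $\int\chi_{j,u}=j^{-10}$ and $\nu_j(u)\ge e^{-2j^2}$, the estimate for $\EE_0\chi_j$ follows. Part (i) transfers it to $\EE_0\Psi_j$.
\end{proof}

Let $h_1,\dots,h_m$ be pairwise at least $1$ apart, and let $R\le r\le J$. Prescribe admissible values $u_j^{(i)}$ for the labels $u_j(h_i)$, $r\le j\le J$. By \eqref{eq:cov}, part (ii) applies to every $j<J$. Call the array \emph{regular} if also $\EE_0\chi_J\ge e^{-J^3}$. By \eqref{eq:mv} and part (i), the labels in block $J$ are admissible but irregular with probability at most $t^Ce^{-J^3}$. This will always be negligible.

The \emph{weight} of a regular array is $\Psi=\prod_{j=r}^J\Psi_j$, and we put $X_i=\sum_{j=r}^Ju_j^{(i)}$. The height of $\Psi$ is at most $2mL\sum_{j\ge R}j^{30}e^{-j}$. We take $R_0(m)$ so large that this is at most $\e_0L$, where $\e_0=\delta_0/20$ (or $\e_0=1/200$ in the unitary model). Let $\PP_\Psi$ and $\PP_{0,\Psi}$ be the laws with densities proportional to $\Psi$ with respect to $\PP$ and $\PP_0$.

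Lemma~\ref{lem:block} and \eqref{eq:mv} give
\begin{equation}\label{eq:mass}
\EE\Psi\sim\EE_0\Psi=(1+\OO(1/R))\,\EE_0[\chi_J]\prod_{i=1}^m\prod_{j=r}^{J-1}\nu_j(u^{(i)}_j).
\end{equation}
Next, $0\le\Psi-\prod_j\chi_j\le\sum_j\mathcal E_j\prod_{j'\ne j}\Psi_{j'}$, and the right side has mean $\OO(e^{-R^5}\EE\Psi)$. Hence, for any function $0\le F\le1$ of the model and of the other labels,
\begin{equation}\label{eq:cond}
0\le\EE\Psi\cdot\EE_\Psi F-\EE\big[F\,\ind_{\{\text{labels as prescribed}\}}\big]\ll e^{-R^5}\EE\Psi .
\end{equation}

\begin{lemma}[Linear statistics under a weight]\label{lem:norms}
Let $q\ge2$, and let $\|\cdot\|_q$ be the norm in $L^q(\PP_{0,\Psi})$. For every linear statistic $A$ and every block $j$,
\begin{equation}\label{eq:subg}
\PP_{0,\Psi}(|A_j|>x)\ll\exp\big(j^3-cx^2/\sigma(A_j)^2\big),\qquad\|A_j\|_q\ll\sigma(A_j)(\sqrt q+j^2).
\end{equation}
For $r\le r'\le J$,
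\begin{equation}\label{eq:offset}
\sum_{j\ge r'}\|Y_j(h_i)-u_j^{(i)}\|_q\ll q^{4/5},\qquad\sum_{j\ge r'}\|Y_j(h_i)-u_j^{(i)}\|_2\ll1/r'.
\end{equation}
\end{lemma}

\begin{proof}
The blocks remain independent under $\PP_{0,\Psi}$, and $(\EE_0\Psi_j^2)^{1/2}/\EE_0\Psi_j\ll e^{j^3}$. The Cauchy--Schwarz inequality and \eqref{eq:hoeff} give the tail bound, and integration gives the norm bound.

By \eqref{eq:chi} and Lemma~\ref{lem:block}(i), $\PP_{0,\Psi}(|Y_j(h_i)-u_j^{(i)}|>j^{-2})\ll e^{-j^4}$. H\"older's inequality and \eqref{eq:subg} then give
\[
\|Y_j(h_i)-u_j^{(i)}\|_q\ll j^{-2}+e^{-j^4/2q}\sqrt{\log j}\,(\sqrt q+j^2).
\]
Summing over $j$ proves \eqref{eq:offset}.
\end{proof}

\subsection{Tail bounds under a weight}

\begin{lemma}[Selberg's estimates]\label{lem:selberg}
Let $400\le y\le L/2$, $\eta=y/L$ and $\psi(x)=\min\{1,(2-x)_+\}$. Put
\[
A_y=\eta\sum_\lambda\lambda\psi(\eta\lambda)c_\lambda e^{-\lambda(\eta+\ii h)},\qquad P_y=\Re\sum_\lambda\psi(\eta\lambda)c_\lambda e^{-\lambda(\eta+\ii h)}.
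\]
Then
\begin{align}
|f_h(z)|&\ll(y+|A_y|)/\Re z&&(\Re z>0,\ |z|\le2y),\label{eq:sel1}\\
|\cZ(x+\ii h)|&\ll e^{y}|\cZ(\eta+\ii h)|&&(-\eta\le x\le\eta),\label{eq:sel2}\\
M(h)&\le P_y+\OO(y+|A_y|).\label{eq:sel3}
\end{align}
\end{lemma}

\begin{proof}
Let $\rho$ run over the zeros of $\cZ$ on the imaginary axis. For $\Re s>0$, with $\Re s\le2$ in the first formula,
\begin{align*}
\frac{\cZ'}{\cZ}(s)&=-\frac L2+\sum_\rho\frac1{s-\rho}+\OO(1),\\
\frac{\cZ'}{\cZ}(s)&=-\sum_\lambda\lambda\psi(\eta\lambda)c_\lambda e^{-\lambda s}+\eta\sum_\rho\frac{e^{(\rho-s)/\eta}-e^{2(\rho-s)/\eta}}{(s-\rho)^2}+\OO(e^{-\Re s/\eta}).
\end{align*}
We use the first formula only for real parts and for differences. For $\zeta$ these are the Hadamard formula and \citet[Theorem~14.20]{Tit}. In the unitary model the same residue computations give them without error terms.

Let $F=\sum_\rho\Re(\eta+\ii h-\rho)^{-1}$. Comparing the two formulas at $s=\eta+\ii h$ gives
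\[
F\le L/2+\OO(1)+|A_y|/\eta+(e^{-1}+e^{-2})F .
\]
Hence $F$ and $(\cZ'/\cZ)(\eta+\ii h)$ are $\OO((y+|A_y|)/\eta)$. If $|s-\ii h|\le2\eta$, then $|s-\rho|\gg(\Re s/\eta)|\eta+\ii h-\rho|$. Subtracting the first formula at $s$ and at $\eta+\ii h$ therefore gives \eqref{eq:sel1}.

The real part of the first formula is at least $-L/2-\OO(1)$. Together with the functional equation, this gives \eqref{eq:sel2}.

Integrating the second formula from $\eta+\ii h$ to $+\infty+\ii h$ gives $\log|\cZ(\eta+\ii h)|=P_y+\OO(y+|A_y|)$. Combining this with \eqref{eq:sel2} at $h+v/L$ and with \eqref{eq:sel1} proves \eqref{eq:sel3}.
\end{proof}

\begin{lemma}[Conditional tails]\label{lem:tails}
Let $\Psi$ be the weight of a regular array on the blocks $r\le j\le J$.
\begin{enumerate}
\item[(i)] For each compact set $\mathcal D\subset\{\Re z>0\}$ there is $C$ such that $\PP_\Psi(\sup_{\mathcal D}|f_h|>Cy)\ll e^{-y}$, uniformly in $h$ and $y\ge1$.
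\item[(ii)] For each $B>0$ there is $C$ such that $\PP_\Psi(M(h_1)-X_1>y)\le e^{Cr-By}$ for $0\le y\le t^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $400\le y\le L/2$ and $q=2\lfloor y/200\rfloor$. Every sum below involves only $\lambda\le2L/y$. The $q$th power of its modulus thus has height at most $L/50$, and by \eqref{eq:mv} we may compute that moment under $\PP_{0,\Psi}$.

The part of $A_y$ in block $j$ has size $\OO(\min\{1,ye^{-j}\})$, and it vanishes if $j<\min\{J,\log y-2\}$. So \eqref{eq:subg} gives $\|A_y\|_q\ll\sqrt y$. By Markov's inequality, $\PP_\Psi(|A_y|>y)\ll e^{-cy\log y}$. With \eqref{eq:sel1} this proves (i) for $y\le L/2$. For larger $y$ the event is empty, since \eqref{eq:sel1} with $y=L/2$ gives $f_h\ll L$ on $\mathcal D$.

For (ii), take $y\le t^3$, $h=h_1$ and $\ell=\lceil\log y\rceil$. The statistic $A'=P_y-\sum_{j\ge\ell}Y_j$ has the same block sizes as $A_y$, up to $\OO(t^{-20})$. Hence $\|A'\|_q\ll\sqrt y$. Now
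\[
P_y-X_1=A'+\sum_{j\ge\max\{\ell,r\}}(Y_j-u_j^{(1)})+\sum_{\ell\le j<r}Y_j-\sum_{r\le j<\ell}u_j^{(1)} .
\]
The first sum has norm $\OO(y^{4/5})$ by \eqref{eq:offset}. The second is independent of $\Psi$ under $\PP_0$, and has norm $\OO(\sqrt{yr})$. The third is at most $\ell^2$ in modulus. Therefore
\[
\PP_\Psi(|P_y-X_1|>y)\ll\big(Cy^{-1/5}+C\sqrt{r/y}\big)^q .
\]
For any given $B'$, this is $\OO(e^{-B'y})$ once $y$ exceeds a large multiple of $r$. By \eqref{eq:sel3}, $M(h_1)-X_1\ll y$ outside these events. Rescaling $y$ proves (ii) in that range, and (ii) is trivial for $y\ll r$.
\end{proof}

\section{The local field under a weight}\label{sec:local}

\subsection{Twisted ratios}

For lists $\bb A$, put
\[
x(\lambda)=\sum_{\mathcal A}e^{-\lambda\alpha}-\sum_{\mathcal C}e^{-\lambda\gamma},\qquad y(\lambda)=\sum_{\mathcal B}e^{-\lambda\beta}-\sum_{\mathcal D}e^{-\lambda\delta}.
\]
Let $\Gamma=\sum(c_\lambda x(\lambda)+\overline{c_\lambda}\,y(\lambda))$, summed over the primes with $\log p\le\lambda_R$ and all their powers. In the arithmetic model $e^\Gamma$ is the product of the corresponding $\cQ_p$. For a polynomial $\Psi$ in these primes, define
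\begin{equation}\label{eq:RPsi}
\cR_\Psi(\bb A)=\EE_0[\Psi e^{\Gamma}]\,\langle z_R\rangle\prod_{\log p>\lambda_R}\EE_0[\cQ_p]\langle1-p^{-1-\cdot}\rangle,
\end{equation}
where $z_R(s)=\zeta(1+s)\prod_{\log p\le\lambda_R}(1-p^{-1-s})$. In the unitary model the last product in \eqref{eq:RPsi} is omitted, and
\[
z_R(s)=(1-e^{-s})^{-1}\exp\Big(-\sum_{\lambda\le\lambda_R}e^{-\lambda s}/\lambda\Big).
\]
Raising the cutoff $\lambda_R$ does not change $\cR_\Psi$. So $\cR_\Psi$ is defined for every polynomial $\Psi$, and it is linear in $\Psi$.

\begin{lemma}[Twisted ratios]\label{lem:twisted}
Fix the list lengths and $0<c<C$. Suppose that the shifts have real parts in $[c/L,C/L]$ and imaginary parts at most $L^C$ in modulus, and that they are separated as in Conjecture~\ref{conj}. If $\Psi\ge0$ has height at most $\e_0L$, then
\begin{equation}\label{eq:twisted}
\EE[\Psi\,\cQ(\bb A)]=\sum_{\text{swaps}}\mathfrak x(\Sigma)\,\cR_\Psi(\bb A^{S,S'})+\oo(\EE_0\Psi).
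\end{equation}
\end{lemma}

\begin{proof}
In both models we adjoin extra numerator factors and extract a coefficient.

\medskip
{\bf Step 1. The arithmetic model.} The polynomial $\Psi$ has at most $T^{2\e_0}$ terms $(a/b)^{-\ii\tau}$, with $ab\le T^{\e_0}$ and coefficients bounded by $\EE_0\Psi$. It suffices to prove \eqref{eq:twisted} for one such term with error $\OO((ab)^{3/5}T^{-\delta_0/2})$.

With $\Theta=T^{\delta_0/2}$, define
\[
\mathcal T_aF=\frac{a^{1/2}}{\ii\sqrt\pi\,\Theta}\int_{\Re s=1/10}F(s)\,a^se^{s^2/\Theta^2}\rd s .
\]
This maps $n^{-1/2-s}$ to $(a/n)^{1/2}\exp(-\Theta^2\log^2(a/n)/4)$. It therefore extracts the $a$th coefficient of a Dirichlet series, up to an error smaller than any power of $T$. Its norm on bounded functions is $\OO(a^{3/5})$, and the range $|\Im s|>T^{\delta_0}$ is negligible.

Adjoin $\alpha'$ to $\mathcal A$ and $\beta'$ to $\mathcal B$, both of real part $1/10$. Apply $\mathcal T_a$ in $\alpha'$ and $\mathcal T_b$ in $\beta'$ to \eqref{eq:ratios}. On the left, move the contours to the right. The poles of $\zeta$ are met at height about $T$ and contribute negligibly, and RH bounds $\cQ(\bb A)$ by a power of $T$. The result is $\EE[(a/b)^{-\ii\tau}\cQ(\bb A)]$, up to a negligible error.

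On the right, a swap that moves $\alpha'$ or $\beta'$ has $\mathfrak x(\Sigma)\ll T^{-1/10}$. Its factor $\cR$ is $\OO(T^\e)$, because $\zeta^{\pm1}$ is evaluated to the right of $3/4$, with the numerator factors at distance at least $c/L$ from the pole. These swaps are absorbed in the error.

For any other swap, let $\bb A'$ denote the swapped original lists, and extend $U_p$ to a completely multiplicative function $U(n)$. The factor $\cR$ equals
\[
\sum_{a',b'\ge1}a'^{\,-1/2-\alpha'}\,b'^{\,-1/2-\beta'}\;\cR_{U(a')\overline{U(b')}}(\bb A').
\]
Indeed, when all shifts have large real parts, both sides are the same absolutely convergent Euler product. When the real parts in $\bb A'$ are at least $-1/100$, the Fourier coefficients of the $\cQ_p$ give
\[
\cR_{U(a')\overline{U(b')}}(\bb A')\ll|\langle\zeta(1+\cdot)\rangle|\,\big(a'b'/(a',b')^2\big)^{-12/25}.
\]
The series thus converges absolutely, and the identity persists by analytic continuation. The operators $\mathcal T_a$ and $\mathcal T_b$ extract the term $(a',b')=(a,b)$, as required.

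\medskip
{\bf Step 2. The unitary model.} Let $z(s)=(1-e^{-s})^{-1}$. For $N$ larger than $|\mathcal C|$ and $|\mathcal D|$, and denominator shifts of positive real part, the ratios theorem \citep{CFZ,CS08} states that $\EE\cQ(\bb A)=\sum_{\text{swaps}}e^{-N\Sigma}\langle z\rangle$ exactly, with $\langle z\rangle$ evaluated at the swapped lists.

Adjoin any number of shifts $\alpha'_i$ to $\mathcal A$ and $\beta'_i$ to $\mathcal B$. Put $e^{-\alpha'_i}=\varsigma x_i$ and $e^{-\beta'_i}=\varsigma y_i$, with generic $x_i,y_i$, and let $\varsigma\to0$. A swap that moves a new shift contributes $\OO(\varsigma^{N-|\mathcal C|-|\mathcal D|})$, so it does not affect the Taylor coefficients in $\varsigma$ of order at most $N/2$.

For the remaining swaps, the new shifts multiply $\langle z\rangle$ by
\[
\exp\Big(\sum_\lambda\frac{x'(\lambda)y(\lambda)+x(\lambda)y'(\lambda)+x'(\lambda)y'(\lambda)}{\lambda}\Big),
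\]
where $x'(\lambda)=\sum_ie^{-\lambda\alpha_i'}$ and $y'(\lambda)=\sum_ie^{-\lambda\beta_i'}$. By the Gaussian moment generating function, this is also the effect of inserting $\prod\cZ(\alpha_i')\prod\cZ^*(\beta_i')$ in the reference expectation in \eqref{eq:RPsi}, coefficient by coefficient. By Newton's identities, the Taylor coefficients of order at most $N/2$ of such products span all polynomials of height at most $N/2$. So \eqref{eq:twisted} holds with no error.
\end{proof}

\subsection{The conditional local limit}

Call $(h_1,\dots,h_m)$ \emph{generic} if $|\sum_ie_ih_i|\ge t$ for every nonzero integer vector $(e_i)$ with $\sum_ie_i=0$ and $\max_i|e_i|\le t$. A single point is generic, and the points of a generic tuple are at least $t$ apart. In the unitary model we take $m=1$.

Let $\mathcal U=\prod_{j\ge R}(j^{-10}\Z\cap[-j,j])$, with the product topology. It is compact. For a regular array on the blocks $R\le j\le J$, define
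\[
\xi_i(v)=e^{-X_i}\,|\cZ(\ii h_i+\ii v/L)|,\qquad v\in\R .
\]

\begin{proposition}[Conditional local limit]\label{prop:local}
There is a continuous family $(\pi_{\bb u})_{\bb u\in\mathcal U}$ of probability laws on $C(\R)$, the same for both models, with the following property. Let $L\to\infty$ along generic tuples and regular arrays such that, for each fixed $i$ and $j$, the value $u_j^{(i)}$ is eventually equal to the $j$th coordinate of $\bb u^{(i)}\in\mathcal U$. Then the law of $(\xi_1,\dots,\xi_m)$ under $\PP_\Psi$ converges to $\pi_{\bb u^{(1)}}\otimes\dots\otimes\pi_{\bb u^{(m)}}$.
\end{proposition}

\begin{proof}
We pass from ratios to logarithmic derivatives, then to the height of the field, and finally to the critical line. Constants in this proof may depend on $R$ and on the ratio under consideration.

\medskip
{\bf Step 1. Convergence of ratios.} Consider a product of ratios $\cZ(\ii h_i+a/L)/\cZ(\ii h_i+z/L)$ and of conjugates of such ratios. The numbers $a$ and $z$ are fixed, with positive real parts, and the numbers $a$ are distinct. The shifts form $m$ groups, according to the index $i$. We evaluate each term of \eqref{eq:twisted}, divided by $\EE_0\Psi$.

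For fixed $w\ne0$, Mertens' formula, or the asymptotics of the harmonic sum, gives in both models
\[
z_R(w/L)\to\frac{e^{R-\gamma_{\mathrm E}}}{w}\exp\Big(\int_0^{e^{-R}}\frac{1-e^{-wv}}{v}\rd v\Big).
\]
The reciprocal also converges at $w=0$. This handles the factors of $\langle z_R\rangle$ within one group. The value $w=0$ does not occur in the numerator, because the numbers $a$ are distinct. For factors linking two groups we have $|\Im s|\ge1/2$, and the prime number theorem under RH gives $z_R(s)\to1$. The last product in \eqref{eq:RPsi} tends to $1$. By independence of the blocks, what remains is
\[
\mathfrak x(\Sigma)\prod_{j=R}^J\EE_{0,\Psi}\,e^{\Gamma_j}.
\]

Let $e_i$ be the number of entries of $S$ in group $i$, minus the number of entries of $S'$ in that group. After the swap,
\[
x(\lambda)=\sum_ie^{-\ii\lambda h_i}x_i(\lambda/L),\qquad y(\lambda)=\sum_ie^{\ii\lambda h_i}y_i(\lambda/L),
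\]
where $x_i$ and $y_i$ are fixed exponential sums with $x_i(0)=-e_i$ and $y_i(0)=e_i$. The constant terms $x_i(0)$ and $y_i(0)$ make a purely imaginary contribution to $\Gamma_j$. The rest of $\Gamma_j$ has size $\OO(e^{-j})$.

If some $e_i\ne0$, then \eqref{eq:subg} gives $|\EE_{0,\Psi}e^{\Gamma_j}|\le1+\OO(j^2e^{-j})$. Also $\mathfrak x(\Sigma)\ll|\sum_ie_ih_i|^{-1}\le1/t$. So this term tends to zero.

If all $e_i=0$, then the swap consists of one swap in each group. Here $L\Sigma$ is constant and $\mathfrak x(\Sigma)\to e^{-L\Sigma}$. By \eqref{eq:subg}, $\EE_{0,\Psi}e^{\Gamma_j}=1+\OO(j^2e^{-j})$ uniformly, so it suffices to treat each fixed $j$. Split $\Gamma_j=\sum_i\Gamma_j^{(i)}$ according to the groups. Under $\PP_0$, the pairs $(Y_j(h_i),\Gamma^{(i)}_j)$ converge to jointly Gaussian pairs by Lindeberg's theorem. Their covariances are integrals against $\rd v/v$ over $(e^{-j-1},e^{-j}]$, and are the same in both models. Different pairs are independent in the limit, by the prime number theorem and the Riemann--Lebesgue lemma. Uniform integrability follows from \eqref{eq:hoeff}. Hence $\EE_{0,\Psi}e^{\Gamma_j}$ converges to a product over $i$, whose $i$th factor depends only on the $i$th group of shifts, on its swap, and on $u_j^{(i)}$.

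Thus the $\PP_\Psi$-mean of the product of ratios converges, boundedly on compact sets of such parameters. The limit is a product over $i$ of quantities that depend on the array only through $\bb u^{(i)}$, and that do not depend on the model.

\medskip
{\bf Step 2. Logarithmic derivatives.} The derivative of $\cZ(\ii h+a/L)/\cZ(\ii h+z/L)$ at $a=z$ is $f_h(z)$. Apply Cauchy's formula in each variable $a$, on pairwise disjoint small circles. Step~1 then shows that all mixed moments of the $f_{h_i}(z)$ and their conjugates converge, and that the limits factor over $i$.

By Lemma~\ref{lem:tails}(i), these variables have uniformly bounded exponential moments, and the $f_{h_i}$ are tight as holomorphic functions on $\Re z>0$. So $(f_{h_i})_i$ converges in law. The limits are independent, and the law of the $i$th depends only on $\bb u^{(i)}$.

\medskip
{\bf Step 3. The height of the field.} Put $Z_i=\log|\cZ(\ii h_i+1/L)|-X_i$. Fix $r>R$ and $\iota>0$. Let $\omega\in C_c^\infty(\R)$ take values in $[0,1]$, equal $1$ on $[0,(1-\iota)e^{-r}]$, and vanish on $[e^{-r},\infty)$. Put $W_i=\sum_\lambda\omega(\lambda/L)c_\lambda e^{-\ii\lambda h_i}$. By \eqref{eq:mv} and Lemma~\ref{lem:norms},
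\[
\EE_\Psi\Big|\Re W_i-\sum_{j\ge r}u_j^{(i)}\Big|\ll r^2\sqrt\iota+1/r+\oo(1).
\]

Write $e^x\omega(x)=\int\Omega(v)e^{-\ii vx}\rd v$. Then $\Omega$ is a Schwartz function with $\int\Omega=1$, and
\[
W_i=\int_\R\Omega(v)\log\cZ\big(\ii h_i+(1+\ii v)/L\big)\rd v+\oo(1).
\]
To see this, move the contour into the region of absolute convergence. Under RH the only obstruction is the branch cut ending at the pole of $\zeta$. It lies at height about $T$, where $\Omega$ is negligible. Consequently,
\[
Z_i=-\Re\int_\R\Omega(v)\int_1^{1+\ii v}f_{h_i}(z)\rd z\,\rd v-\sum_{R\le j<r}u_j^{(i)}+\OO_{L^1(\PP_\Psi)}\big(r^2\sqrt\iota+1/r+\oo(1)\big).
\]
Lemma~\ref{lem:tails}(i) gives $\EE_\Psi|f_{h_i}(1+\ii v)|\ll1$ for $|v|\le L$, and the range $|v|>L$ is negligible by trivial bounds. So the outer integral may be restricted to a large fixed interval, at an arbitrarily small cost in $L^1(\PP_\Psi)$.

Taking $r$ large and then $\iota$ small, we have approximated $Z_i$ by continuous functionals of $f_{h_i}$ that depend only on $\bb u^{(i)}$. Hence the pairs $(f_{h_i},Z_i)$ converge jointly to independent limits.

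\medskip
{\bf Step 4. The critical line.} The function $\Xi_i(z)=\cZ(\ii h_i+z/L)/\cZ(\ii h_i+1/L)$ equals $\exp\int_1^zf_{h_i}$ on $\Re z>0$. By \eqref{eq:sel2}, its supremum on any fixed disc is tight. By Montel's theorem and the identity theorem, it converges in law as an entire function, jointly with $Z_i$. Since $\xi_i(v)=e^{Z_i}|\Xi_i(\ii v)|$, this proves the convergence and defines $\pi_{\bb u}$.

Finally, let $\bb u_n\to\bb u$. Choose $L_n$ so large that the law at $L_n$ with labels $\bb u_n$ is within $1/n$ of $\pi_{\bb u_n}$. The convergence just proved, applied along $L_n$, gives $\pi_{\bb u_n}\to\pi_{\bb u}$.
\end{proof}

\section{High points}\label{sec:high}

Fix $k>0$ and $k'\in(0,k)$, with $k'>1$ if $k>1$. Let $V$ satisfy $\kappa:=V/t\to k$, and put
\[
\fp=\fa(k)\,\frac{e^{-V^2/t}}{\sqrt{\pi t}}.
\]
The event $\cG(h)$ requires that the labels $u_j=u_j(h)$ satisfy three conditions:
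\begin{enumerate}
\item[(G1)] $|u_j|\le j$ for $R\le j<J$, and $|u_J|\le t^{1/4}$;
\item[(G2)] $\sum_{R\le j<r}u_j\ge k'r-R^2$ for $R\le r\le J$;
\item[(G3)] $|\sum_{R\le j\le J}u_j-V|\le R^2$.
\end{enumerate}
We realize $\nu_j$ by rounding independent $\mathcal N(0,1/2)$ variables $g_j$. The total rounding error over $j\ge r$ is $\OO(1/r)$. Let $\widetilde\PP$ be the law under which the $g_j$ have mean $\kappa$ instead. For $n$ variables, the density of the original law with respect to $\widetilde\PP$ is $\exp(\kappa^2n-2\kappa\sum g_j)$.

\subsection{Discarding atypical labels}

\begin{lemma}\label{lem:bad}
Uniformly in $h$, we have $\PP(M(h)>V)\ll\fp$ and
\[
\PP\big(\{M(h)>V\}\setminus\cG(h)\big)\le\big(\OO(e^{-cR^2})+\oo(1)\big)\fp .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:chi}, $|u_j|>j$ forces $|Y_j|>j/2$, except with probability $\OO(e^{-j^5})$. A moment of order $cj^2/\sigma(Y_j)^2$ and \eqref{eq:mv} show that the labels with $j\ge t/2$ are all admissible, except with probability $\exp(-ct^2/\log t)=\oo(\fp)$. We may also assume that $u_J$ is regular.

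Let $r\in[R,t/2+1]$ be the least index such that all labels with $j\ge r$ are admissible. Prescribe those labels, and let $\Psi$ be their weight and $X$ their sum. If $r>R$, then $u_{r-1}$ is not admissible. The same moment bound shows that this has $\PP_\Psi$-probability $\OO(e^{-cr^2})$.

Put $\varpi_R=1$, and $\varpi_r=e^{-cr^2}$ for $r>R$. We apply \eqref{eq:cond}, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:tails}(ii) with $B=8k+2$. The probability that these labels occur, that $r$ is the least index, and that $M(h)>V$, is
\[
\ll\varpi_re^{Cr}\min\{1,e^{-B(V-X)/2}\}\,\EE_0\Psi\le\varpi_re^{Cr}e^{2\kappa(X-V)-c|X-V|}\,\EE_0\Psi .
\]
Sum this over the arrays in some set $\mathcal S$, using \eqref{eq:mass} and the change of measure. The result is
\begin{equation}\label{eq:sumbad}
\ll\varpi_re^{Cr}e^{-2\kappa V+\kappa^2(J-r)}\sum_{|w|\le J}\EE_0[\chi_{J,w}(Y_J)]\,e^{2\kappa w}\;\widetilde\EE\big[e^{-c|X-V|}\ind_{\mathcal S}\big],
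\end{equation}
where $w$ is the value of $u_J$.

By \eqref{eq:chi} and \eqref{eq:base}, the sum over $w$ without its last factor is $\OO(\lambda_J^{\kappa^2})$. Also $e^{-2\kappa V+\kappa^2J}\lambda_J^{\kappa^2}=e^{-V^2/t}$. The sum of the $g_j$ with $t/2<j<J$ has density $\OO(t^{-1/2})$, so the last factor is $\OO(t^{-1/2})$. Thus \eqref{eq:sumbad} is $\OO(\varpi_re^{Cr}\fp)$. Summing over $r$, with one fixed value of $R$, proves the first claim. The terms $r>R$ contribute $\OO(e^{-cR^2}\fp)$.

Let $r=R$. If (G3) fails, the last factor in \eqref{eq:sumbad} is $\OO(e^{-cR^2}t^{-1/2})$. The terms with $|w|>t^{1/4}$ contribute $\oo(\fp)$, by \eqref{eq:hoeff}. Since $k'<k$, Chernoff's bound shows that (G2) fails at an index $r'$ with $\widetilde\PP$-probability $\OO(e^{-c(R^2+r')})$. For $r'\le t/2$ this event is independent of the $g_j$ with $j>t/2$, so the factor $t^{-1/2}$ is retained. For $r'>t/2$ the probability is $\OO(e^{-ct})$. Summing over $r'$ finishes the proof.
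\end{proof}

\subsection{Joint asymptotics at several points}

Let $\bb u=(u_j)_{j\ge R}$ be the roundings of independent $\mathcal N(k,1/2)$ variables. Let $\cG_\infty$ be the event that $\bb u\in\mathcal U$ and that the inequality in (G2) holds for every $r\ge R$. Define a finite measure on $C(\R)$ by
\begin{equation}\label{eq:mu}
\mu_R(F)=e^{k^2(\gamma_{\mathrm E}-R)}\,\EE\Big[\ind_{\cG_\infty}\int_{-R^2}^{R^2}e^{-2kx}\int F(e^x\xi)\,\pi_{\bb u}(\rd\xi)\,\rd x\Big].
\end{equation}
It does not depend on the model. Put $\xi_h^V(v)=e^{-V}|\cZ(\ii h+\ii v/L)|$ and
\[
\cK(\bb h)=\EE_0\Big[\prod_{i=1}^me^{2\kappa Y_J(h_i)}\Big]\Big/\big(\EE_0e^{2\kappa Y_J(0)}\big)^m .
\]
By Jensen's inequality and \eqref{eq:hoeff}, $t^{-C}\le\cK\le t^C$. If $m=1$, then $\cK=1$.

\begin{proposition}\label{prop:joint}
If $h_1,\dots,h_m$ are pairwise at least $1$ apart, then
\begin{equation}\label{eq:upper}
\PP\Big(\bigcap_i\cG(h_i)\Big)\ll e^{CR^2}\fp^m\cK(\bb h).
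\end{equation}
If $0\le F\le1$ is continuous $\mu_R$-almost everywhere, then, uniformly over generic tuples,
\begin{equation}\label{eq:joint}
\EE\Big[\prod_i\ind_{\cG(h_i)}F(\xi^V_{h_i})\Big]=\fp^m\cK(\bb h)\Big\{(1+\OO(1/R))\,\mu_R(F)^m+\OO(e^{-R^4})+\oo(1)\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
We first carry out the sum over the labels, and then insert the local limit.

\medskip
{\bf Step 1. The Gaussian blocks.} Let $\varphi:\mathcal U\times[-R^2,R^2]\to[0,1]$ be continuous, and let $|w|\le t^{1/4}$. Let $u_j$, $R\le j<J$, be the roundings of the $g_j$. Complete them by zeros to a sequence $\bb u$, and put $x=w+\sum u_j-V$. Let $\cG$ denote conditions (G1)--(G3) with $u_J=w$. The change of measure gives
\[
\EE[\ind_\cG\varphi(\bb u,x)]=(1+\OO(1/R))\,e^{-V^2/t+2\kappa w}\lambda_J^{-\kappa^2}e^{-\kappa^2R}\;\widetilde\EE\big[\ind_\cG\,\varphi(\bb u,x)e^{-2\kappa x}\big].
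\]
We claim that, uniformly in $w$,
\begin{equation}\label{eq:llt}
\sqrt{\pi t}\;\widetilde\EE\big[\ind_\cG\,\varphi(\bb u,x)e^{-2\kappa x}\big]\to\EE\Big[\ind_{\cG_\infty}\int_{-R^2}^{R^2}e^{-2kx}\varphi(\bb u,x)\rd x\Big].
\end{equation}

Fix a large $r$. As in the proof of Lemma~\ref{lem:bad}, the event that (G3) holds while (G1) or (G2) fails at an index beyond $r$ has probability $\OO_R(e^{-cr}t^{-1/2})$. By uniform continuity, $\varphi$ changes by little if the coordinates beyond $r$ are set to zero. The rounding errors beyond $r$ total $\OO(1/r)$.

Given $g_R,\dots,g_r$ in a bounded set, the variable $w+\sum_{j\le r}u_j+\sum_{j>r}g_j-V$ is Gaussian. Its mean is $\OO(t^{1/4})$ and its variance is asymptotic to $t/2$. So its density is $(1+\oo(1))/\sqrt{\pi t}$ on bounded sets. Letting $L\to\infty$ and then $r\to\infty$ proves \eqref{eq:llt}.

\medskip
{\bf Step 2. The last block.} By \eqref{eq:chi} and \eqref{eq:hoeff}, summing over regular $(w_1,\dots,w_m)$ with $|w_i|\le t^{1/4}$ gives
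\[
\sum\EE_0\Big[\prod_i\chi_{J,w_i}(Y_J(h_i))\Big]\prod_ie^{2\kappa w_i}\sim\EE_0\prod_ie^{2\kappa Y_J(h_i)}\sim\cK(\bb h)\big(\fa(k)(e^{\gamma_{\mathrm E}}\lambda_J)^{\kappa^2}\big)^m .
\]
The additive errors are negligible here, because the middle expression is at least $1$. Combine this with \eqref{eq:mass} and with Step~1 for $\varphi=1$. The sum of $\EE_0\Psi$ over the regular arrays that satisfy (G1)--(G3) at every $h_i$ is then $\OO(e^{CR^2}\fp^m\cK(\bb h))$. This proves \eqref{eq:upper}.

\medskip
{\bf Step 3. The local limit.} By approximation from above and below, we may assume that $F$ is continuous. Put $\varphi(\bb u,x)=\int F(e^x\xi)\pi_{\bb u}(\rd\xi)$. For a given array, $\xi^V_{h_i}=e^{X_i-V}\xi_i$. Proposition~\ref{prop:local} and the compactness of $\mathcal U\times[-R^2,R^2]$ give
\[
\EE_\Psi\prod_iF(\xi^V_{h_i})=\prod_i\varphi(\bb u^{(i)},X_i-V)+\oo(1),
\]
uniformly over generic tuples and over the arrays of Step~2. Insert this in \eqref{eq:cond} and sum over the arrays. By Step~2, the errors total $\fp^m\cK(\bb h)(\OO(e^{CR^2-R^5})+\oo(1))$. Given $w_1,\dots,w_m$, the main term factors over $i$ by \eqref{eq:mass}. Steps~1 and~2 evaluate it and give \eqref{eq:joint}.
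\end{proof}

\subsection{Proof of Theorem~\ref{thm:moments}}

Let $F(\xi)=\ind_{\{\xi(0)>1\}}$. For each $\xi$, at most one $x$ satisfies $e^x\xi(0)=1$. So $F$ is continuous $\mu_R$-almost everywhere. Lemma~\ref{lem:bad} and \eqref{eq:joint} with $m=1$ show that $\mu_R(F)\ll1$, and that in both models
\[
\limsup_{L\to\infty}\big|\fp^{-1}\PP(\log|\cZ(0)|>V)-\mu_R(F)\big|\ll1/R .
\]
Hence $\mu_R(F)$ has a limit $\mu(k)$ as $R\to\infty$, and in both models
\begin{equation}\label{eq:tail}
\PP(\log|\cZ(0)|>V)=(\mu(k)+\oo(1))\,\fa(k)\frac{e^{-V^2/t}}{\sqrt{\pi t}}\qquad\text{whenever }V/t\to k .
\end{equation}
This holds for every $k>0$. By compactness, the probability is $\OO(t^{-1/2}e^{-V^2/t})$ uniformly for $V/t$ in a compact subset of $(0,\infty)$.

Now write
\[
\EE|\cZ(0)|^{2k}=2k\int_\R e^{2kV}\PP(\log|\cZ(0)|>V)\rd V .
\]
The range $V\le kt/4$ contributes at most $L^{k^2/2}$. We have $\EE|\cZ(0)|^{4k}\ll L^{4k^2+\e}$, by \citet{Sou} in the arithmetic model and by \citet{KS} in the unitary model. So the range $V\ge2kt$ contributes $\OO(L^\e)$. In the remaining range, substitute $V=kt+v\sqrt t$. Dominated convergence and \eqref{eq:tail} give
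\[
\EE|\cZ(0)|^{2k}=(2k\mu(k)+\oo(1))\,\fa(k)\,L^{k^2}.
\]
In the unitary model, \citet{KS} proved that
\[
\EE|\cZ(0)|^{2k}=\prod_{n=1}^N\frac{\Gamma(n)\Gamma(n+2k)}{\Gamma(n+k)^2}\sim\fg(k)N^{k^2}.
\]
Therefore $\mu(k)=\fg(k)/(2k)$. In the arithmetic model this gives \eqref{eq:KS}, and \eqref{eq:tail} becomes \eqref{eq:LD}. \qed

\section{The maximum}\label{sec:max}

In this section $k>k'>1$, and all positions lie on the grid $L^{-1}\Z$.

\subsection{Close pairs and the averaged kernel}

\begin{lemma}[Close pairs]\label{lem:pairs}
Let $\bb h$ be generic, and let $R\ge R_0(m+1)$. There is $\epsilon_{R,m}(K)$, tending to zero as $K\to\infty$, such that for large $L$,
\[
\sum_{h':\,K/L<|h'-h_1|\le1}\PP\Big(\cG(h')\cap\bigcap_i\cG(h_i)\Big)\le\epsilon_{R,m}(K)\,\fp^m\cK(\bb h).
\]
The same sum over all $|h'-h_1|\le1$ is $\OO_R(\fp^m\cK(\bb h))$.
\end{lemma}

\begin{proof}
Let $r=r(h')$ be the largest integer not exceeding $J$ with $Cr^4e^r\le L|h'-h_1|$, where $C$ is large. If $K$ is large, then $r>R$, and the least value of $r$ that occurs tends to infinity with $K$. Each value of $r$ is taken by $\OO(r^{21}e^r)$ points $h'$.

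By \eqref{eq:cov}, Lemma~\ref{lem:block}(ii) applies to the $m+1$ points $h',h_1,\dots,h_m$ in every block $R\le j<r$. From $\cG(h')$ we keep only that the labels in these blocks are admissible and have sum at least $k'r-R^2$. Bound the probability of each array by the mean of the product of the polynomials $D_{j,u}$, and use \eqref{eq:mv}. The labels at $h'$ then contribute a separate factor
\[
\ll\PP\Big(\sum_{R\le j<r}g_j\ge k'r-R^2\Big)\le e^{-k'^2r+2k'R^2}.
\]
The labels at the $h_i$ contribute $\OO_R(\fp^m\cK(\bb h))$, as in the proof of \eqref{eq:upper}. Since $k'>1$, the series $\sum_rr^{21}e^{(1-k'^2)r}$ converges, which proves the first claim. The second follows on applying \eqref{eq:upper} to the $\OO_R(1)$ nearest points $h'$.
\end{proof}

\begin{lemma}[Averaged kernel]\label{lem:kernel}
In the arithmetic model, for fixed $\theta>0$, the average of $\cK(\bb h)$ over all $m$-tuples of grid points in $I_\theta$ tends to $1$.
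\end{lemma}

\begin{proof}
Put $H=L^\theta$ and $\Pi(h)=e^{2\kappa Y_J(h)}/\EE_0e^{2\kappa Y_J(h)}$. Let $\overline\Pi$ be the average of $\Pi(h)$ over the grid. The quantity in question is $\EE_0\overline\Pi^m$. Every fixed moment of $\overline\Pi$ is bounded by a power of $t$. By the Cauchy--Schwarz inequality, it suffices to show that $\EE_0\overline\Pi^2=1+\OO(t^{-B})$ for every $B$.

Split the primes at $P=t^{B'}$, so that $\cK(h,h')=\cK_\le\cK_>$. A Taylor expansion at each prime gives
\[
\log\cK_>=2\kappa^2\varrho(h-h')+\OO(P^{-1/2}),\qquad\varrho(\Delta)=\sum_{P<p\le e^{\lambda_J}}\frac{\cos(\Delta\log p)}{p}\ll\log t .
\]
By the mean value theorem of \citet{MV}, the average of $\varrho(h-h')^2$ is $\OO(1/P+t/H+t^{C}/L)$. The last term accounts for replacing the grid by an integral. So $\cK-\cK_\le$ has average $\OO(t^{C-B'/2})$, where $C$ does not depend on $B'$.

Let $\widehat\Pi(a/b)$, with $a,b$ coprime, be the Fourier coefficients on the torus of the factor of $\Pi(0)$ that comes from $p\le P$. Then $\widehat\Pi(1)=1$, and the average of $\cK_\le$ is
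\[
\sum_{a/b}|\widehat\Pi(a/b)|^2\,\big|\mathrm{avg}_h\,(a/b)^{-\ii h}\big|^2 .
\]
If $1<ab\le H^{1/2}$, the inner average is $\OO(H^{-1/2})$. Computing prime by prime,
\[
\sum_{a/b}|\widehat\Pi(a/b)|^2(ab)^{1/\log P}=\prod_{p\le P}(1+\OO(1/p))\ll t .
\]
Hence the terms with $a/b\ne1$ total $\OO(t/H+tH^{-1/(2\log P)})$. This is smaller than any power of $1/t$. Taking $B'$ large completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:max}}

For a positive integer $K$, put
\[
F_K(\xi)=\ind_{\{\max_{[-K,0]}\xi\,\le\,1\,<\,\max_{[0,1]}\xi\}}.
\]
Because of the integration over $x$ in \eqref{eq:mu}, $F_K$ is continuous $\mu_R$-almost everywhere. Choose $K=K(R)$ so that $\epsilon_{R,m}(K)\le1/R$ for every $m\le R$ with $R_0(m+1)\le R$.

Let $I$ be $[0,1]$ or $I_\theta$. A grid point $h$ with $[h,h+1/L]\subset I$ is a \emph{leader} if $\cG(h)$ holds and $F_K(\xi_h^V)=1$. Two leaders are more than $K/L$ apart. A leader is \emph{isolated} if $\cG(h')$ fails at every grid point $h'\in I$ with $K/L<|h'-h|\le1$. Let $\mathcal N$ be the number of isolated leaders. They are pairwise more than $1$ apart.

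\medskip
{\bf Step 1. Reduction to isolated leaders.} If $\mathcal N\ge1$, the maximum over $I$ exceeds $V$. Conversely, suppose that it does. The event that $M(h)>V$ at one of the $\OO(K)$ grid points nearest the ends of $I$ has probability $\OO(K\fp)$. Outside this event, the leftmost $h$ in $I$ with $M(h)>V$ satisfies $F_K(\xi_h^V)=1$. It is an isolated leader unless $\cG(h)$ fails or a close pair occurs. Lemmas~\ref{lem:bad} and~\ref{lem:pairs} give
\begin{equation}\label{eq:reduce}
0\le\PP\Big(\max_{h\in I}\log|\cZ(\ii h)|>V\Big)-\PP(\mathcal N\ge1)\le|I|\,L\fp\,\big(\OO(1/R)+\oo(1)\big).
\end{equation}

\medskip
{\bf Step 2. The unit interval.} Let $I=[0,1]$. Then $\mathcal N\le1$, so $\PP(\mathcal N\ge1)=\EE\mathcal N$. Lemma~\ref{lem:bad} and \eqref{eq:joint} give $\mu_R(F_K)\ll1$. By \eqref{eq:joint}, Lemma~\ref{lem:pairs} and \eqref{eq:reduce},
\[
\limsup_{L\to\infty}\Big|(L\fp)^{-1}\PP\Big(\max_{0\le h\le1}\log|\cZ(\ii h)|>V\Big)-\mu_R(F_{K(R)})\Big|\ll1/R .
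\]
So $\mu_R(F_{K(R)})$ has a finite limit $\mu^*(k)$ as $R\to\infty$. In both models the probability is $(\mu^*(k)+\oo(1))L\fp$.

To see that $\mu^*(k)>0$, fix a large $R$. Let $Z$ count the grid points $h\in[0,1-1/L]$ at which $\cG(h)$ holds and $M(h)>V$. By \eqref{eq:tail} and Lemma~\ref{lem:bad}, $\EE Z\gg L\fp$. By Lemma~\ref{lem:pairs}, $\EE Z^2\ll_RL\fp$. Hence $\PP(Z\ge1)\ge(\EE Z)^2/\EE Z^2\gg_RL\fp$.

Comparing with \eqref{eq:tail}, we obtain \eqref{eq:h} with $\fh(k)=2k\mu^*(k)/\fg(k)$. The arithmetic model then gives \eqref{eq:unit}.

\medskip
{\bf Step 3. Expanding intervals.} Let $I=I_\theta$, $k=\sqrt{1+\theta}$ and $V=kt-(\log t)/(4k)+x$. Then $V^2/t=k^2t-\frac12\log t+2kx+\oo(1)$, so
\[
|I|\,L\fp\to\frac{2\fa(k)}{\sqrt\pi}e^{-2kx},\qquad\mu^*(k)\,|I|\,L\fp\to\Lambda:=\frac{\fa(k)\fg(k)\fh(k)}{k\sqrt\pi}e^{-2kx}.
\]
The $m$th factorial moment $\EE(\mathcal N)_m$ is the sum, over tuples with mutual distances greater than $1$, of the probability that every $h_i$ is an isolated leader.

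The tuples that are not generic form a proportion $\OO(t^{m+1}L^{-\theta})$ of all tuples. By \eqref{eq:upper} and the bound $\cK\le t^C$, they contribute $\oo(1)$. For a generic tuple, \eqref{eq:joint} and Lemma~\ref{lem:pairs} show that the probability is
\[
\fp^m\cK(\bb h)\big(\mu^*(k)^m+\OO(1/R)+\oo(1)\big).
\]
Lemma~\ref{lem:kernel} therefore gives, for each fixed $m$,
\[
\limsup_{T\to\infty}|\EE(\mathcal N)_m-\Lambda^m|\ll1/R .
\]
The Bonferroni inequalities state that
\[
\sum_{m=0}^{2n+1}\frac{(-1)^m}{m!}\EE(\mathcal N)_m\le\PP(\mathcal N=0)\le\sum_{m=0}^{2n}\frac{(-1)^m}{m!}\EE(\mathcal N)_m .
\]
Combine them with \eqref{eq:reduce}, and let $T\to\infty$, then $R\to\infty$, and finally $n\to\infty$. The probability that the maximum over $I_\theta$ is at most $V$ tends to $e^{-\Lambda}$. This is \eqref{eq:gumbel}. \qed

\end{document}
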